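\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\E{\mathcal E}
\def\G{\mathcal G}
\def\one{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}

\title{Spectral Gap Criteria for Conservative Spin Systems\footnote{\textbf{Keywords:} Canonical Ensemble, Poincar\'e Inequality, Non-Convex Potential, Stein Kernel, Muckenhoupt Condition}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Poincar\'e inequality for $N$ independent real spins conditioned on their sum. Varadhan asked for which single-site potentials it holds uniformly in $N$ and in the mean spin.

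We answer this question for all potentials which satisfy a weak local regularity condition, for instance all semiconvex ones. The gap is uniform if and only if it is so for $N=2$, and if and only if the potential is a bounded perturbation of a uniformly convex function. At a fixed mean spin no convexity is needed: the gap is uniform in $N$ if and only if the single-site measure with that mean has a gap. Finally, we show that the two-spin and the single-site criterion both fail without local regularity.

The proof extends functions from the constraint hyperplane along the flow of the Stein kernel and then applies weighted Hardy inequalities.
\end{abstract}

\section{Introduction and Main Results}

Spectral gap estimates for systems with a conservation law are a basic tool in the theory of hydrodynamic limits. For unbounded spins, Varadhan \cite{V} raised the problem of characterizing the single-site potentials for which the gap is uniform in the number of spins and in their mean, cf.\ the formulation in \cite[Section 1.2]{BM}. Uniform convexity is sufficient by the Brascamp--Lieb inequality \cite{BL}. Bounded perturbations of a quadratic potential were treated in \cite{LPY,Ch,GOVW}. Caputo \cite{Ca} allowed perturbations, bounded in $C^2$, of uniformly convex potentials with polynomial growth. Menz and Otto \cite{MO} proved the logarithmic Sobolev inequality for perturbations, bounded in $C^1$, of arbitrary uniformly convex potentials.

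At a fixed mean spin, convex potentials of slower growth were studied in \cite{BW,BC,BM}. Barthe and Milman \cite{BM} also treat non-convex potentials whose negative curvature is small compared with the single-site logarithmic Sobolev constant. All of these results give sufficient conditions, and all keep the potential close to a convex one in some sense. In this paper we give conditions which are necessary and sufficient.

\smallskip
Throughout, $\mu(dx)=w(x)\,dx$ is a probability measure on $\R$ with a bounded density $w=e^{-V}$. For $N\ge2$ and $m\in\R$ the canonical ensemble is the probability measure
\[
\nu_{N,m}(dx)=\frac1{Z_N}\prod_{i=1}^Nw(x_i)\,dx_1\cdots dx_{N-1}
\quad\text{on}\quad H=\Big\{x\in\R^N:\sum_ix_i=Nm\Big\}.
\]
We write $\nabla f=(\partial_1f,\dots,\partial_Nf)$ for the gradient tangential to $H$. Let $\gamma(N,m)\in(0,\infty]$ be the best constant in
\[
\Var_{\nu_{N,m}}(f)\le\gamma(N,m)\,\E(f),\qquad \E(f)=\int|\nabla f|^2\,d\nu_{N,m},
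\]
for bounded Lipschitz functions $f$ on $H$.

We call $V$ \emph{locally regular} if it is finite and there are $\ell,A>0$ such that
\begin{equation}\label{reg}
V(sx+(1-s)y)\le sV(x)+(1-s)V(y)+A\qquad\text{for }|x-y|\le\ell,\ s\in[0,1].
\end{equation}
This holds if $V''$ is bounded below, if $V$ is uniformly continuous, if $V$ is bounded, and for sums of such functions. Our answer to Varadhan's question is the following.

\begin{theorem}\label{thmvar}
For a locally regular potential $V$ the following are equivalent.
\begin{enumerate}
\item[i)] $\sup_{N\ge2}\sup_{m\in\R}\gamma(N,m)<\infty$.
\item[ii)] $\sup_{m\in\R}\gamma(2,m)<\infty$.
\item[iii)] $V=\varphi+\psi$, where $\psi$ is bounded and $\varphi(x)-\varepsilon x^2$ is convex for some $\varepsilon>0$.
\end{enumerate}
\end{theorem}

Convexity is thus forced by uniformity in $m$. Uniformity in $N$ does not require it. Adding an affine function to $V$ leaves $\nu_{N,m}$ unchanged, so at a given $m$ one chooses, if there is one, the exponential tilt of $\mu$ with mean $m$. We denote this tilt again by $\mu$.

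\begin{theorem}\label{thmfix}
Let $V$ be locally regular, and let $\mu$ have mean $m$ and finite variance. Then the following are equivalent.
\begin{enumerate}
\item[i)] $\sup_{N\ge2}\gamma(N,m)<\infty$.
\item[ii)] $\liminf_{N\to\infty}\gamma(N,m)<\infty$.
\item[iii)] $\mu$ satisfies a Poincar\'e inequality.
\item[iv)] There are $c,C>0$ such that $V(y)\ge V(x)+c|y-x|-C$ whenever $x$ lies between $m$ and $y$.
\end{enumerate}
\end{theorem}

For example, the theorem applies to $V(x)=|x|+\sqrt{1+|x|}-\theta x+\mathrm{const}$ with $|\theta|<1$. This potential is concave on both half-lines and is not within bounded distance of any convex function.

The sufficiency part of both theorems comes from the next estimate, in which $w$ may vanish and \eqref{reg} is not assumed.

\begin{theorem}\label{thmmain}
Let $\mu$ have mean $m$ and variance $\sigma^2$. Suppose that for some $K\ge1$
\begin{equation}\label{M}
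w\le \frac K\sigma,\qquad w(y)\le K\,e^{-|y-x|/(K\sigma)}\,w(x)\quad\text{whenever $x$ lies between $m$ and $y$.}
\end{equation}
Then $\gamma(N,m)\le C\sigma^2$ for all $N\ge2$, where $C$ depends only on $K$.
\end{theorem}

Convex potentials satisfy \eqref{M} with a universal $K$, see Lemma \ref{lemconv}. For them the theorem is the case of the Kannan--Lov\'asz--Simonovits bound which is discussed in \cite{BM} and asked for in \cite{Ca}. Since $\nabla f$ is orthogonal to the constant vectors, we also obtain the usual consequence for the Ginzburg--Landau dynamics.

\begin{corollary}
Assume \eqref{M}, and place the spins on the vertices of a connected graph whose Laplacian has spectral gap $\lambda_2$. Then
\[
\Var_{\nu_{N,m}}(f)\le\frac{C\sigma^2}{\lambda_2}\sum_{i\sim j}\int(\partial_if-\partial_jf)^2\,d\nu_{N,m}.
\]
In particular, on a cube of side $L$ in $\mathbb Z^d$ the relaxation time is at most $C\sigma^2L^2$.
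\end{corollary}

For potentials which violate \eqref{reg} we do not have a characterization. The following negative result shows that the criteria above do not extend to them.

\begin{proposition}\label{propex}
There are bounded, strictly positive densities with the following properties.
\begin{enumerate}
\item[i)] $\sup_m\gamma(2,m)<\infty$, and all exponential tilts of $\mu$ satisfy a Poincar\'e inequality with the same constant, but $\sup_m\gamma(4,m)=\infty$.
\item[ii)] $\mu$ is symmetric and satisfies a Poincar\'e inequality, but $\gamma(N,0)=\infty$ for every even $N$.
\end{enumerate}
\end{proposition}

\textit{Strategy of proof.} The inductive methods of \cite{LPY,Ca,MO} condition on part of the spins, and therefore need estimates at every value of the mean. Under \eqref{M} such estimates can be false. We compare $\nu_{N,m}$ directly with the product measure instead. This idea is due to Barthe and Milman \cite{BM}, who thicken $H$ in the normal direction and then need curvature bounds.

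Our first step is to choose another direction, namely the field $(\tau(x_1),\dots,\tau(x_N))$, where $\tau$ is the Stein kernel of $\mu$. Its divergence with respect to $\mu^{\otimes N}$ vanishes at every point of $H$. In the moment map coordinates of \cite{CK,F} its flow is a translation. The second step is to extend a function from $H$ along this flow and to tensorize the variance. Each of the resulting one-dimensional terms is estimated by a Hardy inequality, so that no derivative of $V$ appears. This works on a set $\G$ of configurations in which the flow does not degenerate. The third step is to control the complement of $\G$ by the energy, in the spirit of the Lyapunov method \cite{BBCG}.

The necessity parts rest on Muckenhoupt's condition for Hardy's inequality \cite{Mu} and on the reflection symmetry of the two-spin ensemble.

\section{Stein Kernel and Integration by Parts Formula}\label{sec2}

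In this and the next section we assume \eqref{M} and, after an affine change of variables, $m=0$ and $\sigma=1$. Positive constants $c,C$ depend only on $K$. We write $\nu=\nu_{N,0}$ and $p(y)=\prod_jw(y_j)$. The Euclidean norm is $|y|$, and $|y|_1=\sum_j|y_j|$.

By \eqref{M} the set $\{w>0\}$ is an interval. Let $I$ be its interior. We put
\[
q(x)=\int_x^\infty s\,w(s)\,ds=-\int_{-\infty}^xs\,w(s)\,ds,\qquad\tau(x)=\frac{q(x)}{w(x)}\quad(x\in I).
\]
Then $q>0$ on $I$, and \eqref{M} gives
\begin{equation}\label{tauup}
q(x)\le K^2(K+|x|)\,w(x).
\end{equation}
Let $r=1/(4K)$. Since $w\le K$ we have $\mu([-r,r])\le1/2$. As $\mu$ is centered,
\begin{equation}\label{q0}
q(0)=\tfrac12\int|s|\,\mu(ds)\ge\frac1{16K}.
\end{equation}
Hence $q\ge1/(32K)$ on $[-r,r]$, and by \eqref{tauup}
\begin{equation}\label{core}
w\ge c\quad\text{on }[-r,r].
\end{equation}
Together with \eqref{M} this gives
\begin{equation}\label{partner}
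w(y)\le C\,w(x)\qquad\text{if }y\le0\text{ and }y\le x\le r.
\end{equation}

On compact subsets of $I$ the function $\tau$ is bounded above and below. So $\xi(x)=\int_0^xds/\tau(s)$ is increasing and locally bi-Lipschitz. It maps $I$ onto $\R$. At an infinite end of $I$ this follows from \eqref{tauup}, and at a finite end from $1/\tau=-q'/(xq)$ and $q\to0$. We define
\[
X=\xi^{-1},\qquad U=-\log q(X),\qquad J_b=X([-b,b]).
\]
Then $X'=\tau(X)$ a.e.\ and $U'=X$, and the image of $\mu$ under $\xi$ is $e^{-U(z)}dz$. Thus $X$ is the moment map of $\mu$.

\begin{lemma}\label{lemX}
For all $z,t\in\R$ we have $1+|X(z+t)|\le e^{C|t|}(1+|X(z)|)$. For every $b\ge1$,
\[
\tau\ge c_b\ \text{ on }J_b,\qquad\mu(I\setminus J_b)\le Ce^{-cb},
\]
where $c_b>0$ depends only on $K$ and $b$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{tauup} and Gronwall's lemma. It gives $U(z)\le U(0)+|z|e^{C|z|}$. Since $\tau(X)\ge e^{-U}/K$, the second claim follows from \eqref{q0}. In particular $|X(z)|\ge c$ for $|z|\ge1$, so that $U(z)\ge U(0)+c(|z|-1)$. As $q(0)\le1$, this proves the third claim.
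\end{proof}

For $y\in H\cap I^N$ we abbreviate $\tau_j=\tau(y_j)$, $T=\sum_j\tau_j$ and $T_i=T-\tau_i$. Let $\hat\mu$ be the product measure $\prod_je^{-U(z_j)}dz_j$ on $\R^N$.

\begin{proposition}\label{propdis}
The map $(y,t)\mapsto z=(\xi(y_j)+t)_{j\le N}$ is a locally bi-Lipschitz homeomorphism of $(H\cap I^N)\times\R$ onto $\R^N$. In these coordinates
\[
\hat\mu(dz)=Z_N\,T(y)\,e^{-\Psi(y,t)}\,\nu(dy)\,dt,
\]
where $\Psi(y,0)=\partial_t\Psi(y,0)=0$ and $\partial_t^2\Psi(y,t)=\sum_j\tau\big(X(\xi(y_j)+t)\big)$ for a.e.\ $t$.
\end{proposition}

\begin{proof}
Given $z$, the equation $\sum_jX(z_j-t)=0$ has exactly one solution $t$. By monotonicity it is a $1$-Lipschitz function of $z$ for the sup-norm. This proves the first claim.

Consider the Jacobian matrix in the variables $(y_1,\dots,y_{N-1},t)$, and multiply its $j$-th row by $\tau_j$. The rows become $(e_j,\tau_j)$ for $j<N$ and $(-1,\dots,-1,\tau_N)$. Hence the Jacobian is $T/\prod_j\tau_j$. Since $e^{-U(\xi(y_j))}=\tau_jw(y_j)$, the formula holds with
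\[
\Psi(y,t)=\sum_j\big[U(\xi(y_j)+t)-U(\xi(y_j))\big].
\]
Finally, $\partial_t\Psi(y,0)=\sum_jy_j=0$.
\end{proof}

\begin{proposition}\label{propibp}
Let $gw$ be bounded and integrable with $\int g\,d\mu=0$. Put $Q(x)=\int_x^\infty g\,d\mu$ and $\kappa=Q/w$ on $I$. Then for every compactly supported Lipschitz function $G$ on $H$,
\[
\int\sum_{i,j}\kappa(y_i)\,\tau_j\,(\partial_iG-\partial_jG)\,d\nu=\int G\sum_i\big(g(y_i)\,T_i+\kappa(y_i)\,y_i\big)\,d\nu .
\]
\end{proposition}

\begin{proof}
The functions $Q$ and $q$ are Lipschitz on $\R$ and vanish outside $I$. For $i\ne j$ we have $\kappa(y_i)\tau_j\,p(y)=Q(y_i)q(y_j)\prod_{l\ne i,j}w(y_l)$. Integration by parts in the direction $e_i-e_j$ gives
\[
\int\kappa(y_i)\tau_j(\partial_iG-\partial_jG)\,d\nu=\int G\,\big(g(y_i)\tau_j-\kappa(y_i)y_j\big)\,d\nu .
\]
Now sum over $i\ne j$ and use $\sum_{j\ne i}y_j=-y_i$.
\end{proof}

We shall use the following elementary case of the weighted Hardy inequality of \cite{Mu}.

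\begin{lemma}\label{hardy}
Let $\pi$ be a finite measure on an interval $J$ with left endpoint $s_0\in J$. Suppose that
\[
\pi\big(J\cap[s',\infty)\big)\le C_0\,e^{-c_0(s'-s)}h(s)\qquad\text{for all }s\le s'\text{ in }J.
\]
Then $\int(g-g(s_0))^2d\pi\le\frac{4C_0}{c_0}\int_Jg'(s)^2h(s)\,ds$ for all locally Lipschitz $g$.
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality,
\[
(g(s')-g(s_0))^2\le\frac2{c_0}\int_{s_0}^{s'}g'(s)^2e^{c_0(s'-s)/2}\,ds .
\]
The hypothesis gives $\int_{s'\ge s}e^{c_0(s'-s)/2}\pi(ds')\le2C_0h(s)$, and the claim follows by Fubini's theorem.
\end{proof}

\section{Poincar\'e Inequality}

In this section we prove Theorem \ref{thmmain}. We distinguish the cases $N\ge N_0$ and $N<N_0$, where $N_0=N_0(K)$ is determined by the first case.

\subsection{Case $N\ge N_0$}

Let $n_b(y)$ be the number of indices $j$ with $y_j\in J_b$, and
\[
\G=\{y\in H:\ n_b(y)\ge N/4,\ |y|\le\Lambda\sqrt N\}.
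\]

\begin{proposition}\label{propout}
There are $b,\Lambda\ge1$, depending only on $K$, such that for all large $N$
\[
\int_{\G^c}f^2\,d\nu\le\frac12\int f^2\,d\nu+C\,\E(f).
\]
\end{proposition}

\begin{proposition}\label{propin}
With these $b$ and $\Lambda$, and for all large $N$,
\[
\inf_{a\in\R}\int_\G(f-a)^2\,d\nu\le\frac14\int f^2\,d\nu+C\,\E(f).
\]
\end{proposition}

Here and below, how large $N$ has to be depends only on $K$. The two propositions prove the theorem for $N\ge N_0$. Indeed, let $\int f\,d\nu=0$, and let $a$ attain the infimum above. Applying Proposition \ref{propout} to $f-a$ we obtain
\[
\int f^2d\nu\le\int(f-a)^2d\nu\le2\int_\G(f-a)^2d\nu+C\,\E(f)\le\frac12\int f^2d\nu+C\,\E(f).
\]

\subsubsection{Estimates outside $\G$}

The first two estimates are obtained by moving a bounded number of spins towards the origin.

\begin{lemma}\label{lemmove}
Let $B\subset H$. Let $v_\omega\in H$ be vectors with $|v_\omega|\le R$, indexed by a measure space with measure $d\omega$. Let $a(y,\omega)\ge0$ satisfy $\int a(y,\omega)\,d\omega\ge1/4$ for $y\in B$. Suppose that for all $y'\in H$
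\[
\int a(y'-sv_\omega,\omega)\,p(y'-sv_\omega)\,d\omega\le
\begin{cases}M\,p(y')&\text{for }s\in[0,1],\\ \varepsilon\,p(y')&\text{for }s=1.\end{cases}
\]
Then $\int_Bf^2\,d\nu\le8\varepsilon\int f^2\,d\nu+8MR^2\,\E(f)$.
\end{lemma}

\begin{proof}
For each $\omega$ and a.e.\ $y$,
\[
f(y)^2\le2f(y+v_\omega)^2+2R^2\int_0^1|\nabla f(y+sv_\omega)|^2\,ds .
\]
Multiply by $a(y,\omega)p(y)$, integrate, and substitute $y'=y+sv_\omega$.
\end{proof}

For $y\in H$ we set $P(y)=\sum_jy_j^+=\sum_jy_j^-=|y|_1/2$.

\begin{lemma}\label{lemB1}
There is $L=L(K)$ such that $B_1=\{|y|_1\ge LN\}$ satisfies
$\int_{B_1}f^2d\nu\le\frac18\int f^2d\nu+C\,\E(f)$.
\end{lemma}

\begin{proof}
Let $L=4D$, so that $P\ge2DN$ on $B_1$. We take $\omega=(i,j)$ with the counting measure, $v_\omega=D(e_j-e_i)$ and
\[
a(y,\omega)=\one_{B_1}(y)\,\one_{\{y_i\ge D,\ y_j\le-D\}}\,\frac{y_i^+y_j^-}{P(y)^2}.
\]
On $B_1$ these weights sum to at least $(1-DN/P)^2\ge1/4$.

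If $a(y,\omega)>0$ and $y'=y+sv_\omega$, both spins have moved towards $0$ without crossing it. Hence $p(y)\le K^2e^{-2sD/K}p(y')$ and
\[
a(y,\omega)\le\frac{((y_i')^++D)\,((y_j')^-+D)}{\max(P(y'),2DN)^2}.
\]
The sum of the right hand side over $i,j$ is at most $9/4$. So Lemma \ref{lemmove} applies with $\varepsilon=\frac94K^2e^{-2D/K}$, and it remains to choose $D$ large.
\end{proof}

\begin{lemma}\label{lemB2}
There is $b=b(K)\ge1$ such that $B_2=\{|y|_1<LN,\ n_b<N/4\}$ satisfies
$\int_{B_2}f^2d\nu\le\frac14\int f^2d\nu+C\,\E(f)$ for large $N$.
\end{lemma}

\begin{proof}
On $B_2$ fewer than $N/2$ spins have modulus greater than $2L$. Hence at least $N/8$ spins lie in $E=(X(b),2L]$, or at least $N/8$ lie in $[-2L,X(-b))$. By symmetry it suffices to prove the estimate, with $1/8$ in place of $1/4$, for the set $B$ on which the first alternative holds. Until $b$ is chosen, all constants are independent of $b$.

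By Lemma \ref{lemX} there is $r_0=r_0(K)>0$ with $r_0\le\min(r,X(1))$. Then $P\ge r_0N/8$ on $B$. We move one spin from $E$ into $[0,r_0]$ and let $k=\lceil2L/r_0\rceil$ negative spins absorb the difference. Let $\omega=(i,d,j_1,\dots,j_k)$, with Lebesgue measure for $d\in[0,2L]$ and counting measure for the indices, and
\[
v_\omega=-d\,e_i+\frac dk\sum_{l=1}^ke_{j_l}.
\]
Call $(j_1,\dots,j_k)$ admissible for $y$ if every index $j$ which occurs more than once satisfies $y_j^-\ge2L$. For admissible indices put
\[
a(y,\omega)=\one_B(y)\,\frac8{Nr_0}\,\one_{\{y_i\in E,\ 0\le y_i-d\le r_0\}}\prod_{l=1}^k\frac{y_{j_l}^-}{P(y)},
\]
and put $a=0$ otherwise. Under the probability weights $\prod_ly_{j_l}^-/P$ the inadmissible indices have mass at most $2Lk^2/P$. So $\int a\,d\omega\ge1/2$ on $B$ for large $N$.

Let $a(y,\omega)>0$ and $y'=y+sv_\omega$. By admissibility $y_{j_l}\le y'_{j_l}\le r$ for each $l$. Hence \eqref{partner} gives
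\[
p(y)\le C\,\frac{w(y_i)}{w(y_i')}\,p(y').
\]
Moreover $P(y)\ge\max(P(y'),r_0N/8)$, so that
\[
\prod_l\frac{y_{j_l}^-}{P(y)}\le\prod_l\frac{(y'_{j_l})^-+2L}{\max(P(y'),r_0N/8)}.
\]
The sum of the right hand side over $j_1,\dots,j_k$ is at most $(1+16L/r_0)^k$.

For every $s$ we have $w(y_i)\le Kw(y_i')$, which gives the bound of Lemma \ref{lemmove} with $M=C$. For $s=1$ we have $w(y_i')\ge c$ by \eqref{core}, while
\[
\int_0^{2L}w(y_i'+d)\,\one_E(y_i'+d)\,dd\le\mu(E)\le Ce^{-cb}.
\]
Thus we may take $\varepsilon=Ce^{-cb}$, and it remains to choose $b$ large.
\end{proof}

From now on $L$ and $b$ are fixed. Let $\chi(s)=\min(1,(2-s)^+)$. By Lemma \ref{lemX} there is a $C$-Lipschitz function $\theta:\R\to[0,1]$ which equals $1$ on $J_b$ and vanishes outside $J_{b+1}$. The cutoff
\[
\zeta(y)=1-\chi\Big(\frac8N\sum_j\theta(y_j)\Big)
\]
equals $1$ on $\{n_b\ge N/4\}$, vanishes on $\{n_{b+1}<N/8\}$, and satisfies $|\nabla\zeta|\le C/\sqrt N$.

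The remaining configurations contain very large spins. Such a spin has to be moved against all the others at once, and this is done by Proposition \ref{propibp}.

\begin{lemma}\label{lemB3}
There is $\Lambda=\Lambda(K)\ge1$ such that
\[
B_3=\{|y|_1<LN,\ n_b\ge N/4,\ |y|>\Lambda\sqrt N\}
\]
satisfies $\int_{B_3}f^2d\nu\le\frac18\int f^2d\nu+C\,\E(f)$ for large $N$.
\end{lemma}

\begin{proof}
Let $u=f\,\zeta\,\chi(|y|_1/(LN))$. Then $u=f$ on $B_3$ and $|\nabla u|^2\le2|\nabla f|^2+Cf^2/N$ a.e. Where $u\ne0$, Lemma \ref{lemX} and \eqref{tauup} give
\[
c_*N\le T_i\le T\le CN\qquad\text{for all }i,
\]
with $c_*=c_*(K)>0$.

For $0<\lambda\le1/(2K)$ let
\[
g(x)=e^{\lambda|x|}-\int e^{\lambda|s|}\mu(ds),\qquad W(y)=\sum_ie^{\lambda|y_i|},
\]
and let $\kappa$ be as in Proposition \ref{propibp}. By \eqref{M} the integral in the definition of $g$ is at most $C$, and $|\kappa(x)|\le Ce^{\lambda|x|}$, uniformly in $\lambda$. If $g(x)\ge0$, then $g\ge0$ beyond $x$, and so $x\kappa(x)\ge0$. If $g(x)<0$, then $|\kappa(x)|\le C$. Hence, where $u\neq0$,
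\[
\sum_i\big(g(y_i)T_i+\kappa(y_i)y_i\big)\ge c_*NW-CN^2 .
\]
On the same set, for every $G$,
\[
\Big|\sum_{i,j}\kappa(y_i)\tau_j(\partial_iG-\partial_jG)\Big|\le2T\sum_i|\kappa(y_i)|\,|\nabla G|\le C_*NW|\nabla G|,
\]
where $C_*$ does not depend on $\lambda$.

We apply Proposition \ref{propibp} to $G=u^2/(W+MN)$ with $M\ge1$, and write $\varrho=W/(W+MN)$. Since $|\nabla W|\le\lambda W$, we get after division by $N$
\[
c_*\int u^2\varrho\,d\nu-\frac CM\int u^2d\nu\le2C_*\int|u||\nabla u|\,d\nu+C_*\lambda\int u^2\varrho\,d\nu .
\]
Fix $\lambda\le c_*/(2C_*)$. By Young's inequality,
\[
\int u^2\varrho\,d\nu\le C\Big(\frac1M+\frac MN\Big)\int f^2d\nu+CM\,\E(f).
\]
For $\Lambda=\sqrt{2M}/\lambda$ we have $W\ge\lambda^2|y|^2/2\ge MN$ on $B_3$, hence $\varrho\ge1/2$ there. It remains to choose first $M$ and then $N$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propout}]
We have $\G^c\subset B_1\cup B_2\cup B_3$. Add the estimates of Lemmas \ref{lemB1}, \ref{lemB2} and \ref{lemB3}.
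\end{proof}

\subsubsection{Estimates inside $\G$}

\begin{proof}[Proof of Proposition \ref{propin}]
Let $u=f\,\zeta\,\chi(|y|/(\Lambda\sqrt N))$. Then $u=f$ on $\G$, and $|\nabla u|^2\le2|\nabla f|^2+Cf^2/N$ a.e. Moreover $u$ vanishes outside
\[
\G'=\{n_{b+1}\ge N/8,\ |y|\le\ell\},\qquad \ell:=2\Lambda\sqrt N .
\]
For $y\in\G'$, $|t|\le1$ and every $i$, Lemma \ref{lemX} and \eqref{tauup} give
\begin{equation}\label{speed}
cN\le\sum_{j\ne i}\tau\big(X(\xi(y_j)+t)\big)\le\sum_j\tau\big(X(\xi(y_j)+t)\big)\le CN,\qquad\sum_j\tau_j^2\le CN .
\end{equation}
In particular $cNt^2\le\Psi(y,t)\le CNt^2$ for these $y$ and $t$.

Fix $R\ge1$. In this proof $N$ is large in terms of $R$, while $c$ and $C$ do not depend on $R$. In the coordinates of Proposition \ref{propdis} we define
\[
F(z)=u(y)\,\chi(\sqrt N|t|/R),\qquad z\in\R^N .
\]
By the Efron--Stein inequality \cite{ES},
\begin{equation}\label{ES}
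\Var_{\hat\mu}(F)\le\sum_i\int\Var_i(F)\,d\hat\mu,
\end{equation}
where $\Var_i$ is the variance in the variable $z_i$ alone.

\smallskip
\emph{Step 1: the lines.} Fix $i$ and $(z_j)_{j\ne i}$, and suppose that $F$ does not vanish identically on the corresponding line. Then the line contains a point $(y^0,t^0)$ with $y^0\in\G'$ and $|t^0|\le2R/\sqrt N$. The function
\[
S(t)=-\sum_{j\ne i}X(z_j-t)
\]
is increasing, and the line consists of the points $z_i=t+\xi(S(t))$ with $S(t)\in I$. We parametrize it by $s=y_i=S(t)$. Both $t$ and $z_i$ increase with $s$, and a.e.
\begin{equation}\label{der}
\frac{dt}{ds}=\frac1{T_i},\qquad\frac{dy_j}{ds}=-\frac{\tau_j}{T_i}\quad(j\ne i).
\end{equation}
By \eqref{speed}, $S'\ge cN$ a.e.\ on $[t^0-1,t^0+1]$, and $|S(t^0)|\le\ell$. Hence every $s\in I$ with $|s|\le\ell$ occurs on the line, and the corresponding $t$ satisfies $|t|\le CR/\sqrt N\le1$. For such $s$, Lemma \ref{lemX} shows that $|U'|=|X|\le C\sqrt N$ between $\xi(s)$ and $z_i(s)=\xi(s)+t$. Therefore
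\begin{equation}\label{compare}
e^{-CR}q(s)\le e^{-U}\le e^{CR}q(s)\qquad\text{between $\xi(s)$ and $z_i(s)$.}
\end{equation}

\emph{Step 2: Hardy's inequality.} For $s\in I\cap[0,\ell]$ we obtain from \eqref{compare}, \eqref{tauup} and \eqref{M}
\[
\int_{z_i(s)}^\infty e^{-U}\le\mu([s,\infty))+|t|\,e^{CR}q(s)\le e^{CR}w(s).
\]
On the part of the line where $s\ge\ell$ we have $F=0$. Let $\pi$ be the image under $\min(s,\ell)$ of the measure $e^{-U(z_i)}dz_i$ restricted to $\{s\ge0\}$. By the last display and \eqref{M}, Lemma \ref{hardy} applies to $\pi$ with $h=w$, $c_0=1/K$ and $C_0=e^{CR}$. The same holds on $\{s\le0\}$. Subtracting the value of $F$ at $s=0$, we find
\[
\Var_i(F)\le e^{CR}\int_{I\cap[-\ell,\ell]}\Big(\frac{dF}{ds}\Big)^2w(s)\,ds\le e^{CR}\int_\R\Big(\frac{dF}{ds}\Big)^2e^{-U(z_i)}\,dz_i .
\]
For the second inequality we used $w(s)\,ds=q(s)\,d\xi(s)\le q(s)\,dz_i$ and \eqref{compare}.

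\smallskip
\emph{Step 3: summation.} By \eqref{der} and \eqref{speed}, almost everywhere,
\[
\Big(\frac{dF}{ds}\Big)^2\le C\Big((\partial_iu)^2+\frac{|\nabla u|^2}N\Big)\one_{\{\sqrt N|t|\le2R\}}+\frac{Cu^2}N\,\one_{\{R\le\sqrt N|t|\le2R\}} .
\]
We sum over $i$ and insert the result in \eqref{ES}. By Proposition \ref{propdis}, with $T\le CN$ and $\Psi\ge cNt^2$, integration in $t$ gives
\[
\Var_{\hat\mu}(F)\le e^{CR}Z_N\sqrt N\,\Big(\E(u)+e^{-cR^2}\int u^2d\nu\Big).
\]
On the other hand, $F(z)=f(y)$ if $y\in\G$ and $|t|\le1/\sqrt N$, and there $Te^{-\Psi}\ge cN$. With $a=\int F\,d\hat\mu$ this yields
\[
\Var_{\hat\mu}(F)\ge c\,Z_N\sqrt N\int_\G(f-a)^2d\nu .
\]
The factor $Z_N\sqrt N$ cancels, and
\[
\int_\G(f-a)^2d\nu\le e^{CR}\,\E(f)+e^{CR}\Big(e^{-cR^2}+\frac1N\Big)\int f^2d\nu .
\]
The claim follows by choosing first $R$ and then $N$ large.
\end{proof}

\subsection{Case $N<N_0$}

Now constants may also depend on $N$. On the ball $\mathbb B=\{y\in H:|y|\le r\}$ we have $c\le p\le C$. For a unit vector $e\in H$ let $h(s)=p(se)s^{N-2}$. Since $|e|_1\ge1$, \eqref{M} gives
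\[
h(s')\le Ce^{-(s'-s)/(2K)}h(s)\qquad\text{for }r/2\le s\le s'.
\]
Let $a$ be the Lebesgue average of $f$ over $\mathbb B$. For $\rho\in[r/2,r]$ we apply Lemma \ref{hardy} to the measure $h(s)\,ds$ on $[\rho,\infty)$, whose mass is at most $C$. For a.e.\ $e$ we obtain
\[
\int_r^\infty(f(se)-a)^2h(s)\,ds\le C\int_0^\infty|\nabla f(se)|^2h(s)\,ds+C\,(f(\rho e)-a)^2 .
\]
Averaging over $\rho$ and integrating over $e$ gives
\[
\int_H(f-a)^2p\,dy\le C\int_H|\nabla f|^2p\,dy+C\int_{\mathbb B}(f-a)^2dy .
\]
By the Poincar\'e inequality on $\mathbb B$, the last term is bounded by a multiple of the first term on the right. This completes the proof of Theorem \ref{thmmain}.\hfill$\Box$

\section{Characterization of the Potentials}

It remains to prove Theorems \ref{thmvar} and \ref{thmfix} and Proposition \ref{propex}. After a dilation we may assume that \eqref{reg} holds with $\ell=2$. Note that \eqref{reg} makes $V$ locally bounded. The upper bound is immediate, and the lower bound follows from $V(x)\ge2V(x_0)-V(2x_0-x)-2A$ for $|x-x_0|\le1$.

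\begin{lemma}\label{lemgrowth}
Let $\Phi$ satisfy \eqref{reg} with $\ell=2$. Suppose that $e^{-\Phi}dx$ is a probability measure with median $x_0$ and Poincar\'e constant at most $B/2$. Then
\[
\Phi(y)\ge\Phi(x)+c(y-x)-C\qquad\text{for }x_0+1\le x\le y,
\]
where $c,C>0$ depend only on $A$ and $B$.
\end{lemma}

\begin{proof}
Let $\Theta(y)=\int_y^\infty e^{-\Phi}$. The function $g(x)=\int_{x_0}^ye^{\Phi(s)}\one_{\{s\le x\}}ds$ vanishes on a set of measure $1/2$, so its variance is at least half its second moment. Testing the Poincar\'e inequality with $g$ gives Muckenhoupt's condition
\begin{equation}\label{muck}
\Theta(y)\int_{x_0}^ye^{\Phi}\le B\qquad(y\ge x_0).
\end{equation}

Let $y\ge x_0+1$ and $S=\Phi(y-\frac12)-\Phi(y)$, and suppose that $S\ge\max(A,1)$. By \eqref{reg},
\[
\Phi(y-s)\le\Phi(y)+2Ss+A\ \ \text{ for }0\le s\le\tfrac12,\qquad\Phi\ge\Phi(y)+S-A\ \ \text{ on }[y-1,y-\tfrac12].
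\]
So \eqref{muck} at the point $y-\frac12$ gives $e^{S-2A}\le8SB$. Hence $S\le C$ in all cases, and by \eqref{reg}
\[
\Phi\le\Phi(y)+C\quad\text{on }[y-\tfrac12,y].
\]
Applied twice, this proves the lemma for $y\le x+1$. It also gives $e^{-\Phi(y)}\le C\,\Theta(y-\frac12)$.

Next, by \eqref{reg} we have $\Phi\ge\Phi(x)-A$ on at least one of the intervals $[x-\frac12,x]$ and $[x,x+\frac12]$. So \eqref{muck} gives $\Theta(x+\frac12)\le Ce^{-\Phi(x)}$.

Finally, for $z\ge x_0$ and $h>0$ the Cauchy--Schwarz inequality and \eqref{muck} give $h^2\le B\,\Theta(z)/\Theta(z+h)$. Taking $h=\sqrt{eB}$ and iterating, we get $\Theta(z')\le Ce^{-c(z'-z)}\Theta(z)$ for $z'\ge z$. For $y\ge x+1$ we conclude that
\[
e^{-\Phi(y)}\le C\,\Theta(y-\tfrac12)\le Ce^{-c(y-x)}\,\Theta(x+\tfrac12)\le Ce^{-c(y-x)}e^{-\Phi(x)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmfix}]
Since $w$ is bounded, iv) implies \eqref{M} for some $K$, and hence i) by Theorem \ref{thmmain}. Clearly i) implies ii).

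The marginal of $x_1$ under $\nu_{N,m}$ has the density $w(x)\,w^{*(N-1)}(Nm-x)/w^{*N}(Nm)$. For a bounded density with finite variance, the densities of the normalized sums converge uniformly to the Gaussian density \cite[Chapter VII]{Pe}. So the ratio of the two convolutions tends to $1$ pointwise and stays bounded. Testing with $f(x)=g(x_1)$ shows that the Poincar\'e constant of $\mu$ is at most $\liminf_N\gamma(N,m)$. Thus ii) implies iii).

Finally, iii) implies iv) by Lemma \ref{lemgrowth}, applied to $V(x)$ and $V(-x)$, and by the local boundedness of $V$.
\end{proof}

\begin{lemma}\label{lemconv}
If $V=\varphi+\psi$ with $\varphi:\R\to\R$ convex and $\psi$ bounded, then \eqref{M} holds with $K$ depending only on $\osc\psi$.
\end{lemma}

\begin{proof}
Let $m=0$ and $\sigma=1$, and let constants depend only on $\osc\psi$. The probability density $h$ proportional to $e^{-\varphi}$ satisfies $c\le w/h\le C$, so its variance is at least $c$. A log-concave density on $\R$ is bounded by the reciprocal of its standard deviation \cite[Lemma 5.5]{LV}. Hence $h,w\le C$.

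As in \eqref{q0}, we get $\int x^+d\mu=\int x^-d\mu\ge c$. Since $\sigma=1$, the Cauchy--Schwarz and Chebyshev inequalities give $\mu([0,C])\ge c$ and $\mu([-C,0])\ge c$. So $h\ge c$ at a point on each side of $0$, and $h(0)\ge c$ by log-concavity.

Let $0\le x\le y$. Either $h(x)\ge h(0)$, or $h$ decreases on $[x,\infty)$. In both cases $h(y)\le Ch(x)$. Put $R=e/h(0)\le C$. As $\int h=1$, there is a point of $(0,R]$ where $h\le h(0)/e$. Thus the slope of $\log h$ is at most $-1/R$ on $[R,\infty)$. Together these bounds give $h(y)\le Ce^{-(y-x)/R}h(x)$. The negative half-line is treated in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmvar}]
Assume iii). Every $m\in\R$ is the mean of an exponential tilt of $\mu$. By the Brascamp--Lieb inequality the variance of this tilt is at most $e^{\osc\psi}/(2\varepsilon)$. So i) follows from Lemma \ref{lemconv} and Theorem \ref{thmmain}. Clearly i) implies ii).

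Assume ii). In the coordinate $t=x_1-m$ the measure $\nu_{2,m}$ has the potential
\[
\Phi(t)=V(m+t)+V(m-t)+\mathrm{const},
\]
and its Poincar\'e constant is $\gamma(2,m)/2$. The function $\Phi$ is even and satisfies \eqref{reg} with $2A$ in place of $A$. In particular $0$ is a median, and $\Phi(t)\ge\Phi(0)-2A$ for $|t|\le1$. By Lemma \ref{lemgrowth},
\[
\Delta_tV(m):=V(m+t)+V(m-t)-2V(m)\ge ct-C\qquad\text{for all }m\in\R,\ t\ge0 .
\]
Choose $t_0$ with $ct_0-C=1$. For $t\ge t_0$ let $n=\lfloor t/t_0\rfloor$ and $h=t/n\ge t_0$. Then
\[
\Delta_tV(m)=\sum_{|k|<n}(n-|k|)\,\Delta_hV(m+kh)\ge n^2\ge\frac{t^2}{4t_0^2}.
\]
With $\varepsilon=1/(8t_0^2)$, the function $\tilde V(x)=V(x)-\varepsilon x^2$ therefore satisfies $\Delta_t\tilde V\ge-C'$ for all $t\ge0$.

We conclude by the classical stability argument for convexity \cite{HU,NN}. On a compact interval, let $M<\infty$ be the supremum of the difference between $\tilde V$ and its chord. Every point of the interval is the midpoint of an endpoint and another point of the interval. Hence $M\le M/2+C'/2$, that is, $M\le C'$. On $\R$ the convex envelope $\varphi_0$ of $\tilde V$ is the infimum over all chords, so $\tilde V-C'\le\varphi_0\le\tilde V$. Thus iii) holds with $\varphi=\varphi_0+\varepsilon x^2$.
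\end{proof}

\begin{proof}[Proof of Proposition \ref{propex}]
In both examples $w$ is proportional to $e^{-x^2}(1+g(x))$, where $g\ge0$ is a sum of narrow spikes and $\sup_x\int_x^{x+1}g<\infty$. For any $x_0\in\R$ and $0\le s\le s'$ we then have
\begin{equation}\label{gauss}
\int_{s'}^\infty e^{-t^2}(1+g(x_0\pm t))\,dt\le Ce^{-s'^2}\le Ce^{-(s'-s)}e^{-s^2}.
\end{equation}
By Lemma \ref{hardy}, all tilts of $\mu$ satisfy a Poincar\'e inequality with the same constant. Below, masses and energies are not normalized, which does not affect Rayleigh quotients.

\smallskip
i) Let $\epsilon_1=1/10$, $\epsilon_{k+1}=\delta_k=\epsilon_k^4$ and $a_k=1/\epsilon_k$. We take
\[
g=\sum_kg_k,\qquad g_k=\frac{\epsilon_k}{\delta_k}\,\one_{[a_k-\delta_k,\,a_k+\delta_k]} .
\]
Then $w$ is bounded. The density of $\nu_{2,m}$ is proportional to $e^{-2t^2}(1+g(m+t))(1+g(m-t))$. For $l<k$,
\[
\int g_k(m+t)g_l(m-t)\,dt\le2\epsilon_k\epsilon_l/\delta_l\le2\epsilon_{k-1},
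\]
and these bounds are summable over all pairs $l<k$. The diagonal terms $g_k(m+t)g_k(m-t)$ add up to $\alpha\one_{\{|t|\le t_1\}}$ for some $\alpha\ge0$ and $t_1\le1$. Hence the density equals $e^{-2t^2}(1+\alpha\one_{\{|t|\le t_1\}}+\tilde g(t))$, where $\tilde g\ge0$ and $\int\tilde g\le C$ uniformly in $m$. As in \eqref{gauss}, Lemma \ref{hardy} applies on both half-lines, with $h(t)=e^{-2t^2}(1+\alpha\one_{\{|t|\le t_1\}})$ and constants independent of $m$. So $\sup_m\gamma(2,m)<\infty$.

Now let $N=4$ and $m=a_k$, and write $y_i=x_i-a_k$. On $\{|y|\le1\}$ the density is comparable to $\prod_i(1+g_k(x_i))$. The set $\{\max_i|y_i|\le\delta_k\}$ has mass at least $c(\epsilon_k/\delta_k)^4\delta_k^3=c$. The set $\{\frac12\le|y|\le1\}$ also has mass at least $c$. The function $f=\chi(|y|/\epsilon_k)$ equals $1$ on the first set and $0$ on the second.

On the shell $\{\epsilon_k\le|y|\le2\epsilon_k\}$ at most two spins lie in the spike, because $\sum_iy_i=0$. A term of the product with $j\le2$ factors $g_k$ contributes at most $C\epsilon_k^j\epsilon_k^{3-j}$ to the mass of the shell. So $f$ has energy at most $C\epsilon_k$, and $\gamma(4,a_k)\ge c/\epsilon_k\to\infty$.

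\smallskip
ii) Let $\delta_k=\frac1{10}e^{-k^2/2}$ and $g(x)=\sum_{k\ge1}\delta_k^{-1}\one_{\{||x|-k|\le\delta_k\}}$. Then $w$ is bounded and even. Fix an even $N$, and let constants depend on $N$. Let $z\in H$ have $N/2$ coordinates equal to $k$ and $N/2$ equal to $-k$, and put $f(x)=\chi(8|x-z|)$. On the support of $f$ we have $e^{-|x|^2}=e^{-Nk^2+O(k)}$.

For large $k$, the set $\{f=1\}$ has mass at least $c\,\delta_k^{-1}e^{-Nk^2-Ck}$, and $\{f=0\}$ has mass at least $c$. Where $\nabla f\neq0$, at most $N-2$ spins lie in a spike, so the energy of $f$ is at most $Ce^{-Nk^2+Ck}$. Hence $\gamma(N,0)\ge c\,e^{k^2/2-2Ck}$ for all large $k$, that is, $\gamma(N,0)=\infty$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BBCG} D. Bakry, F. Barthe, P. Cattiaux and A. Guillin. A simple proof of the Poincar\'e inequality for a large class of probability measures including the log-concave case. \emph{Electron. Commun. Probab.} 13 (2008).
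\bibitem{BC} F. Barthe and D. Cordero-Erausquin. Invariances in variance estimates. \emph{Proc. London Math. Soc.} 106 (2013). arXiv:1106.5985.
\bibitem{BM} F. Barthe and E. Milman. Transference principles for log-Sobolev and spectral-gap with applications to conservative spin systems. \emph{Comm. Math. Phys.} 323 (2013). arXiv:1202.5318.
\bibitem{BW} F. Barthe and P. Wolff. Remarks on non-interacting conservative spin systems: the case of gamma distributions. \emph{Stochastic Process. Appl.} 119 (2009).
\bibitem{BL} H. J. Brascamp and E. H. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems. \emph{J. Funct. Anal.} 22 (1976).
\bibitem{Ca} P. Caputo. Uniform Poincar\'e inequalities for unbounded conservative spin systems: the non-interacting case. \emph{Stochastic Process. Appl.} 106 (2003). arXiv:math/0202023.
\bibitem{Ch} D. Chafa\"{\i}. Glauber versus Kawasaki for spectral gap and logarithmic Sobolev inequalities of some unbounded conservative spin systems. \emph{Markov Process. Related Fields} 9 (2003). arXiv:math/0211108.
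\bibitem{CK} D. Cordero-Erausquin and B. Klartag. Moment measures. \emph{J. Funct. Anal.} 268 (2015).
\bibitem{ES} B. Efron and C. Stein. The jackknife estimate of variance. \emph{Ann. Statist.} 9 (1981).
\bibitem{F} M. Fathi. Stein kernels and moment maps. \emph{Ann. Probab.} 47 (2019).
\bibitem{GOVW} N. Grunewald, F. Otto, C. Villani and M. G. Westdickenberg. A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 45 (2009).
\bibitem{HU} D. H. Hyers and S. M. Ulam. Approximately convex functions. \emph{Proc. Amer. Math. Soc.} 3 (1952).
\bibitem{LPY} C. Landim, G. Panizo and H.-T. Yau. Spectral gap and logarithmic Sobolev inequality for unbounded conservative spin systems. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 38 (2002).
\bibitem{LV} L. Lov\'asz and S. Vempala. The geometry of logconcave functions and sampling algorithms. \emph{Random Structures Algorithms} 30 (2007).
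\bibitem{MO} G. Menz and F. Otto. Uniform logarithmic Sobolev inequalities for conservative spin systems with super-quadratic single-site potential. \emph{Ann. Probab.} 41 (2013). arXiv:1307.2338.
\bibitem{Mu} B. Muckenhoupt. Hardy's inequality with weights. \emph{Studia Math.} 44 (1972).
\bibitem{NN} C. T. Ng and K. Nikodem. On approximately convex functions. \emph{Proc. Amer. Math. Soc.} 118 (1993).
\bibitem{Pe} V. V. Petrov. \emph{Sums of Independent Random Variables.} Springer, 1975.
\bibitem{V} S. R. S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions II. In \emph{Asymptotic Problems in Probability Theory: Stochastic Models and Diffusions on Fractals}, Pitman Res. Notes Math. Ser. 283, Longman, 1993.
\end{thebibliography}

\end{document}
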